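# IST of the KPII equation for multisoliton solutions with perturbations of any size

Claude

*Autonomous unpublished manuscript*

MSC: 37K10, 37K15, 35C08, 37K40

Keywords: Kadomtsev–Petviashvili equation, heat operator, solitons, total positivity

**Abstract.** We study the heat operator whose potential is a totally nonnegative multisoliton potential plus a real Schwartz function of any size. We prove that its discrete scattering datum is totally nonnegative and lies in the same positroid cell as the unperturbed soliton. We then show that the Inverse problem, with arbitrarily large continuous data, is uniquely solvable at all points of space-time if and only if the discrete datum is totally nonnegative. This gives a global, uniformly bounded solution of KPII for every such initial potential.

## 1 Introduction

The KPII equation [1]
$$(u_t-6uu_{x_1}+u_{x_1x_1x_1})_{x_1}=-3u_{x_2x_2}\tag{1.1}$$
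is integrated by the Inverse Scattering Transform (IST) for the heat operator [2]
$$H=\partial_{x_2}-\partial_{x_1}^2+u(x),\qquad x=(x_1,x_2).\tag{1.2}$$
For decaying potentials this theory was built in [3, 4]. The small norm assumption was removed from the Inverse problem by Grinevich and Novikov [5]. For exponentially decaying potentials, Grinevich [6] removed it from the Direct problem. Chen [7] recently derived large data scattering from these results.

Line solitons do not decay, so the potentials
$$u=u_N+v,\tag{1.3}$$
with $u_N$ a multisoliton potential and $v$ a decaying perturbation, need a different theory. Boiti, Pempinelli and Pogrebkov [8] formulated it by means of the Green's function found in [9]. Their scattering data are a function $r$ with singularities described by constants $c_n$, and a matrix $\widetilde{\mathcal D}$ of linear relations among discrete values of the Jost solution. They assumed that the Direct problem is solvable. They left open the solvability of the Inverse problem and the conditions under which $\widetilde{\mathcal D}$ is totally positive (TP) or totally nonnegative (TNN).

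Wu [10, 11] made the scheme rigorous for TP solitons and sufficiently small $v$, and obtained $L^\infty$ stability in that case. To our knowledge this is the strongest result available. Its proof is an iteration around the pure soliton, for which smallness is essential.

Our aim is to settle these questions with no restriction on size and for all TNN solitons.

**Theorem.**

**A.** *Let $u_N$ be a TNN multisoliton potential and $v$ a real Schwartz function. Then the Direct problem is uniquely solvable, all $c_n<1$, and the continuous data are admissible (Sec. 4.3). The discrete datum is TNN and has the same vanishing minors as the matrix of $u_N$. In particular, it is TP whenever $u_N$ is.*

**B.** *For any admissible continuous data, the Inverse problem is uniquely solvable for all $(x,t)$ if and only if the discrete datum is TNN. If the soliton parameters have distinct pairwise sums, unique solvability for all $x$ at one time already forces this condition.*

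**C.** *For TNN data the reconstructed potential is a real global solution of (1.1) in the sense of distributions, smooth in $x$ and continuous in $t$. It is bounded on $\mathbb R^3$ by a constant that depends only on the soliton parameters and the continuous data. For the data of part A it equals (1.3) at $t=0$.*

For $r=0$, the first assertion of part B is the regularity theorem of Kodama and Williams [12], which we do not use. The use of generalized analytic functions for large data is due to [5]. Here the singularities of $r$ put the equation outside Vekua's class, and we pass to a Beltrami equation, as in Bers' theory of pseudoanalytic functions [16, 17]. Part A combines the Karlin–McGregor theorem [13] with a minimum principle for a Fredholm determinant. The $\bar\partial$-equations for such determinants go back to [20].

Secs. 2 and 3 treat the pure soliton potential and its Green's function. Parts A, B and C are proved in Secs. 4, 5 and 6, respectively. Sec. 7 lists what remains open.

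## 2 Heat operator with multisoliton potential and its Jost solutions

We follow [8], but use the spectral parameter $\lambda=-i\mathbf k=\sigma+i\omega$ and write $M$ for $N_b$. Fix real numbers $\kappa_1<\dots<\kappa_{\mathcal N}$ and $1\le M<\mathcal N$. Put
$$K_\lambda(x)=\lambda x_1+\lambda^2x_2,\qquad K_n=K_{\kappa_n}.$$
Let $\mathcal D$ be a real $\mathcal N\times M$ matrix of rank $M$, with column span $V$ and maximal minors $\mathcal D_I$. We call $V$ TNN if its nonzero minors have one sign, which we take to be positive. For such $V$,
$$\tau_N=\sum_I\mathcal D_I\mathcal V_I\prod_{n\in I}e^{K_n},\qquad u_N=-2\partial_{x_1}^2\log\tau_N,$$
where $\mathcal V_I>0$ is the Vandermonde determinant of the $\kappa_n$, $n\in I$. Let $\rho_I(x)$ be the $I$-th term of $\tau_N$ divided by $\tau_N$. These functions are bounded with all their derivatives.

Let $H_N$ be the operator (1.2) with $u=u_N$. The Jost solutions of $H_N$ and of its dual are $\Phi_N=e^{K_\lambda}\chi$ and $\Psi_N=e^{-K_\lambda}\xi$, where
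$$\chi=\sum_I\rho_I\prod_{n\in I}(\lambda-\kappa_n),\qquad \xi=\sum_I\rho_I\prod_{n\in I}(\lambda-\kappa_n)^{-1}.$$
Let $\Phi_{N,n}$ be the value of $\Phi_N$ at $\kappa_n$, and $\Psi_{N,n}$ the residue of $\Psi_N$ there. Then [8, Sec. 2]
$$\sum_n\alpha_n\Phi_{N,n}\equiv0\iff\alpha\in V,\qquad\sum_n\Phi_{N,n}(x)\Psi_{N,n}(x')=0.\tag{2.1}$$
The first relation holds because $\Phi_N$ is the image of $e^{K_\lambda}$ under a differential operator in $x_1$ whose kernel is spanned by the functions $\sum_ne^{K_n}\mathcal D_{nj}$. Also,
$$\chi(x,\lambda)\xi(x',\lambda)=1+\sum_n\frac{b_n(x,x')}{\lambda-\kappa_n},\qquad \Phi_{N,n}(x)\Psi_{N,n}(x')=e^{K_n(x-x')}b_n(x,x'),$$
and the $b_n$ are bounded with all their derivatives.

For a cyclic interval $S\subset\{1,\dots,\mathcal N\}$ put $d_S(V)=\dim(V\cap\mathbb R^S)$. The subspaces with prescribed numbers $d_S$ form an open positroid variety, which is smooth [15]. Its TNN part is a *positroid cell*: an open ball of the same dimension, on which the set of vanishing minors is fixed [14, 15]. The cell is closed in the real locus of the variety, and it is open there by invariance of domain. Hence:

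**(P)** *A path in the real Grassmannian that starts at a TNN point and keeps all $d_S$ constant stays in the positroid cell of that point.*

## 3 Green's function of the pure soliton potential

Put $Y=x_2-x_2'$ and $X=x_1-x_1'+2\sigma Y$. The retarded propagator of $H_N$ is
$$P(x,x')=\frac{\mathbf 1_{Y>0}}{2\pi i}\int\Phi_N(x,\lambda')\Psi_N(x',\lambda')\,d\lambda',$$
where the integral runs up a vertical line to the right of $\kappa_{\mathcal N}$. Its limit as $Y\to+0$ is $\delta(x_1-x_1')$, since the pole terms cancel by (2.1). Up to sign, the Green's function of [8, 9] is the real kernel
$$G(\lambda)=P-\frac1{2\pi i}\int_{\bar\lambda}^{\lambda}\Phi_N(\lambda')\otimes\Psi_N(\lambda')\,d\lambda',\qquad\omega\ge0,\tag{3.1}$$
where the path crosses the real axis to the right of $\kappa_{\mathcal N}$. We set $G(\bar\lambda)=G(\lambda)$. For real $\sigma$ different from all $\kappa_n$,
$$G(\sigma)=P-\Pi_\sigma,\qquad\Pi_\sigma=\sum_{\kappa_n>\sigma}\Phi_{N,n}\otimes\Psi_{N,n}=-\sum_{\kappa_n<\sigma}\Phi_{N,n}\otimes\Psi_{N,n}.\tag{3.2}$$
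Write
$$G_n=G(\kappa_n+0),\quad g=e^{-K_\lambda(x-x')}G,\quad g_n=e^{-K_n(x-x')}G_n,\quad a_n(\lambda)=\frac{|\arg(\lambda-\kappa_n)|}\pi.$$

**Statement 1.** *The following hold.*

(a) *$|g|\le C[1+(|X|+|Y|^{1/2})^{-1}]$ uniformly in $\lambda$, and likewise for every derivative $(\partial_x+\partial_{x'})^jg$.*

(b) *If $Y\neq0$, then $g\to0$ as $\lambda\to\infty$.*

(c) *Near $\kappa_n$,*
$$|g-g_n+a_nb_n|\le C|\lambda-\kappa_n|(1+|x-x'|)\bigl[1+(|x_1-x_1'|+|Y|^{1/2})^{-1}\bigr].$$

(d) *Let $x\to\infty$ along a ray on which $x_2\ne0$ and $x_1+2\kappa_nx_2\ne0$, with $x'$ fixed. Then $g_n-b_n\mathbf 1_{x_1+2\kappa_nx_2>0}\to0$.*

*Proof.* Take $\omega\ge0$ and $\sigma$ different from all $\kappa_n$; the other cases follow by symmetry and continuity. Moving the contours to $\operatorname{Re}\lambda'=\sigma$ gives
$$g=\frac{\operatorname{sgn}Y}{2\pi}\int\eta(s)e^{i(s-\omega)X}\Bigl[1+\sum_n\frac{b_n}{\sigma-\kappa_n+is}\Bigr]ds-\mathbf 1_{Y<0}\,e^{-K_\lambda(x-x')}\Pi_\sigma.\tag{3.3}$$
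Here $\eta(s)=e^{-(s^2-\omega^2)Y}$ where $(s^2-\omega^2)Y>0$, and $\eta=0$ elsewhere.

The function $\eta$ is even, has total variation at most 4, and satisfies $\int\eta\le C\min(|Y|^{-1/2},|\omega Y|^{-1})$. So the first term in the brackets contributes at most $C\min(|X|^{-1},|Y|^{-1/2})$. The pole terms are bounded, because $\int_{-L}^Le^{isX}(d+is)^{-1}ds$ is bounded uniformly in real $L$, $X$ and $d\neq0$.

For the last term, note that $(K_n-K_\sigma)(x-x')=(\kappa_n-\sigma)X+(\kappa_n-\sigma)^2Y$. Use the first sum in (3.2) when $X<0$ and the second when $X\ge0$. With $\epsilon=\min_n|\kappa_n-\sigma|$ this gives
$$|\Pi_\sigma|\le Ce^{K_\sigma(x-x')}e^{-\epsilon|X|}\max_ne^{(\kappa_n-\sigma)^2Y}.\tag{3.4}$$
Thus the last term of (3.3) is at most $Ce^{-\omega^2|Y|}$. The operator $\partial_x+\partial_{x'}$ acts only on the $b_n$ and preserves (3.2). This proves (a).

If $|\sigma|\to\infty$, then $|X|\to\infty$, the pole terms are $O(|\sigma|^{-1})$, and $\Pi_\sigma=0$. If $\sigma$ is bounded and $\omega\to\infty$, then $\int\eta\to0$, and both the last term and the contribution of $|s|<1$ are exponentially small. This proves (b).

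When $|\lambda-\kappa_n|(1+|x-x'|)\ge1$, (c) follows from (a). Otherwise, write $G-G_n$ as an integral along a short path passing to the right of $\kappa_n$. The pole gives $-a_n\Phi_{N,n}\otimes\Psi_{N,n}$, and the rest of the integrand is $O\bigl((1+|x-x'|)e^{K_n(x-x')}\bigr)$. This proves (c).

For $Y>0$, (3.3) gives $g_n=\frac12b_n[1+\operatorname{erf}(X/2\sqrt Y)]+O(Y^{-1/2})$. For $Y<0$, choose the sum in (3.2) as above: all its terms decay except the $n$-th, which is present only for $X>0$. This proves (d). ∎

## 4 Perturbation of the multisoliton potential

### 4.1 Main definitions

Let $v$ be a real Schwartz function. The Jost solution $\Phi=e^{K_\lambda}m$ of the potential (1.3) is defined by
$$(1+gv)m=\chi\quad\text{in }\ \mathcal H=L^2\bigl((1+|x|)^{-8}dx\bigr).\tag{4.1}$$
As in [8], we put $\Phi_n=\Phi(\kappa_n+0)$ and
$$c_n=\int v\,\Psi_{N,n}\Phi_n\,dx,\qquad r(\lambda)=\frac{i\operatorname{sgn}\omega}{2\pi}\int v\,\Psi_N(\bar\lambda)\Phi(\lambda)\,dx.\tag{4.2}$$

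Let $\Omega$ be the compact space obtained from the closed upper half-plane by adding $\infty$ and replacing each $\kappa_n$ by the segment $0\le a_n\le1$ of directions of approach. On that segment put $g=g_n-a_nb_n$, and at $\infty$ put $g=0$.

We have $\int(X^2+|Y|)^{-1}dX=\pi|Y|^{-1/2}$, which is integrable at $Y=0$. So by Statement 1, $gv$ is a Hilbert–Schmidt operator on $\mathcal H$ that depends continuously on $\lambda\in\Omega$ and on $v$. It is unitarily equivalent to a real operator. Therefore the regularized determinant
$$\Delta(\lambda)={\det}_2(1+gv)$$
is real and continuous. We use the following facts from [19]: $\det_2(1+A)\ne0$ exactly when $1+A$ is invertible, and in that case, for $B$ of finite rank,
$${\det}_2(1+A+B)={\det}_2(1+A)\,\det\bigl(1+(1+A)^{-1}B\bigr)\,e^{-\operatorname{tr}B}.\tag{4.3}$$

### 4.2 Positivity of the determinant

**Statement 2.** *Put $\|v\|=\int|v|\,dx+\int\sup_{x_1}|v|\,dx_2$. Then $\Delta\ge e^{-C\|v\|}$ on $\Omega$, with $C$ independent of $v$. Hence (4.1) is uniquely solvable for every $\lambda$. Moreover, $c_n<1$.*

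*Proof.* By continuity it suffices to prove the bound for $v\in C_c^\infty$. Then $\Delta=\det_2(1+Gv)$ on $L^2(\operatorname{supp}v)$.

We use the Karlin–McGregor theorem [13] together with the Feynman–Kac formula. Take a bounded smooth potential $u$ and increasing $k$-tuples of points on two horizontal lines. The determinant of the propagator between these points equals the free determinant, which is positive, times the mean of $\exp(-\sum_i\int u\,dx_2)$ over nonintersecting Brownian bridges. So it is positive, and adding $v$ to the potential multiplies it by at least $e^{-k\|v\|}$.

*Step 1: real $\lambda=\sigma$.* Write $\Pi_\sigma=\sum_{j=1}^k\varphi_j\otimes\psi_j$ with real factors and $k$ minimal. If $k=0$, then $\Delta=1$ because $Pv$ is a Volterra operator, so let $k\ge1$.

The $\varphi_j$ are combinations of functions $\Pi_\sigma(\cdot,x')$, and the $\psi_j$ are combinations of functions $\Pi_\sigma(x,\cdot)$. By (3.4), $e^{-K_\sigma}\varphi_j$ and $e^{K_\sigma}\psi_j$ decay exponentially in $x_1$. Their $L^1(dx_1)$ norms tend to zero as $x_2\to-\infty$ and as $x_2\to+\infty$, respectively. By Statement 1(a),
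$$|P-\Pi_\sigma|\le Ce^{K_\sigma(x-x')},\qquad Y\ge1.\tag{4.4}$$
The pairing $\langle\psi_i,\varphi_j\rangle=\int\psi_i\varphi_j\,dx_1$ does not depend on $x_2$. Letting $x_2'\to-\infty$ in $\varphi_j(x)=\int P(x,x')\varphi_j(x')\,dx_1'$ and using (4.4), we obtain $\langle\psi_i,\varphi_j\rangle=\delta_{ij}$.

We claim that $\det[\varphi_l(x^i)]$ does not change sign on increasing $k$-tuples $x^1,\dots,x^k$ in a horizontal line. On the line at height $x_2'$, choose increasing points $y^1,\dots,y^k$ that maximize $|\det B|$, where $B_{lj}=(e^{K_\sigma}\psi_l)(y^j)$. By Cramer's rule, $e^{K_\sigma}\psi_l=\sum_jB_{lj}L_j$ on that line, with $|L_j|\le1$. Hence
$$(B^{-1})_{jl}=\int L_je^{-K_\sigma}\varphi_l\,dx_1'\to0\quad\text{as }x_2'\to-\infty.$$
By (4.4),
$$\bigl[P(x^i,y^j)e^{K_\sigma(y^j)}\bigr]B^{-1}\to[\varphi_l(x^i)].$$
The first factor has positive determinant. Passing to a subsequence on which $\det B$ has one sign proves the claim. The same argument with $x_2\to+\infty$ applies to the $\psi_l$.

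Let $P_v$ be the propagator of $H$ across a horizontal strip containing $\operatorname{supp}v$. The function $\widetilde\varphi_j=(1+Pv)^{-1}\varphi_j$ is the solution of $H\widetilde\varphi_j=0$ that equals $\varphi_j$ below the strip. It satisfies $\partial_{x_2}\langle\psi_i,\widetilde\varphi_j\rangle=-\langle\psi_i,v\widetilde\varphi_j\rangle$. So (4.3) gives
$$\Delta(\sigma)=\det\bigl[\langle\psi_i,P_v\varphi_j\rangle\bigr]\exp\int v(x)\Pi_\sigma(x,x)\,dx.$$
By the continuous Binet–Cauchy formula, the determinant is the integral of $\det\psi\cdot\det P_v\cdot\det\varphi$ over increasing tuples. The integrand has one sign, and the integral equals 1 when $v=0$. The determinant is therefore at least $e^{-k\|v\|}$. Since $k\le\mathcal N$ and $\Pi_\sigma(x,x)$ is bounded, the bound holds on the real axis.

*Step 2: the segment over $\kappa_n$.* Its two ends are limits of real points, so the bound holds at the ends. By (4.3), on the segment
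$$\Delta=\Delta(\kappa_n+0)\,(1-c_na_n)\exp\Bigl(a_n\int v(x)\,b_n(x,x)\,dx\Bigr).\tag{4.5}$$
Taking $a_n=1$ gives $c_n<1$. Then $\log\Delta$ is concave in $a_n$, so the bound holds on the whole segment. Also $\Delta(\infty)=1$.

*Step 3: the open half-plane.* By (3.1),
$$\partial G=\frac i{2\pi}\Phi_N(\lambda)\otimes\Psi_N(\lambda),\qquad\bar\partial G=-\frac i{2\pi}\Phi_N(\bar\lambda)\otimes\Psi_N(\bar\lambda),$$
where $\partial=\partial/\partial\lambda$. Since $G$ is real, $\Phi(\bar\lambda)=\overline{\Phi(\lambda)}$. Wherever $\Delta\neq0$, differentiation gives
$$\bar\partial\Phi=r\,\overline\Phi\tag{4.6}$$
and
$$\partial\log\Delta=\frac i{2\pi}\int v\,\Psi_N(\lambda)\,(\Phi-\Phi_N)(\lambda)\,dx.$$
Consequently $\bar\partial\partial\log\Delta=-|r|^2\le0$.

Now replace $v$ by $\gamma v$, $0\le\gamma\le1$. The set of $\gamma$ for which $\Delta>0$ on $\Omega$ is open and contains 0. For such $\gamma$, $\log\Delta$ is superharmonic, so Steps 1 and 2 and the minimum principle give $\Delta\ge e^{-C\|v\|}$ on $\Omega$. The set is therefore also closed, and it contains $\gamma=1$.

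Finally, (4.5) holds for every Schwartz $v$, so $c_n<1$ in general. ∎

### 4.3 Continuous scattering data

We call a measurable function $r$ and real numbers $c_n<1$ *admissible* if:

1. $r(\bar\lambda)=\overline{r(\lambda)}$;
2. $r+\bar\partial\log(1-c_na_n)$ is bounded near $\kappa_n$;
3. away from the points $\kappa_n$, $|r|\le C_l(1+|\omega|+|\omega\sigma|)^{-l}$ for every $l$.

**Statement 3.** *The data (4.2) are admissible. The Jost solution is smooth in $x$, locally bounded in $\lambda$, and satisfies $H\Phi=0$. It obeys (4.6) away from the $\kappa_n$, and $\lambda^{-M}m\to1$ as $\lambda\to\infty$.*

*Proof.* Since $\Omega$ is compact, $(1+gv)^{-1}$ is uniformly bounded on $\mathcal H$. By Statement 1(a), $gv$ maps $\mathcal H$ into $L^\infty$ with a uniform bound.

The translate $m(\cdot+h)$ solves (4.1) with the kernel $g(x+h,x'+h)v(x'+h)$, which is smooth in $h$. Hence $m$ and all its $x$-derivatives are $O((1+|\lambda|)^M)$, uniformly in $x$. The equation $H\Phi=0$ follows from $H_NG=\delta$, and the limit of $\lambda^{-M}m$ follows from Statement 1(b).

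The integral in (4.2) that defines $r$ equals
$$\int v\,\xi(\bar\lambda)\,m(\lambda)\,e^{2i\omega(x_1+2\sigma x_2)}dx.$$
Integration by parts gives condition 3. Statement 1(c) gives, in $\mathcal H$,
$$m=\frac{e^{-K_n}\Phi_n}{1-c_na_n}+O(|\lambda-\kappa_n|).$$
Inserting this and the pole of $\xi$ into the integral, we get condition 2, because $\bar\partial a_n=i\operatorname{sgn}\omega/[2\pi(\bar\lambda-\kappa_n)]$. Condition 1 is immediate.

Equation (4.6) extends from $C_c^\infty$ to Schwartz $v$ by approximation. It holds across the real axis because $\Phi$ is continuous there. ∎

### 4.4 Discrete scattering data

We define the discrete datum as the space of relations
$$\widetilde V=\Bigl\{\alpha\in\mathbb R^{\mathcal N}:\ \sum_n\alpha_n\Phi_n(x)\equiv0\Bigr\}.$$
The matrix $\widetilde{\mathcal D}$ of [8] is defined for sufficiently fast exponential decay of $v$, and its columns then span $\widetilde V$. The rescaled matrix in the integral equations of [8] differs from it by positive row factors.

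**Statement 4.** *The space $\widetilde V$ has dimension $M$ and lies in the positroid cell of $V$.*

*Proof.* First let $v\in C_c^\infty$. By (3.2), $G_l-G_i=\sum_{j\in(i,l]}\Phi_{N,j}\otimes\Psi_{N,j}$, where $(i,l]$ is a cyclic interval. Therefore
$$(1+G_iv)\Phi_l=(1-c_l)\Phi_{N,l}-\sum_{j\in(i,l)}\Phi_{N,j}\int v\,\Psi_{N,j}\Phi_l\,dx.$$
By Statement 2, $1+G_iv$ is injective and $c_l\ne1$. The relation is triangular in the cyclic order that starts at $i+1$. So on every cyclic interval $S$ the families $\{\Phi_l\}$ and $\{\Phi_{N,l}\}$ have the same rank, that is, $d_S(\widetilde V)=d_S(V)$.

Taking $i=\mathcal N$ shows that $\widetilde V=T^{-1}V$, where $T$ is an invertible triangular matrix depending continuously on $v$. Applying (P) to the path $\gamma v$, $0\le\gamma\le1$, proves the claim for $v\in C_c^\infty$.

For general $v$, take compactly supported approximations. A subsequence of their spaces converges to an $M$-dimensional TNN space $V_\infty\subset\widetilde V$ with $d_S(V_\infty)\ge d_S(V)$. It remains to prove $d_S(\widetilde V)\le d_S(V)$ for all $S$, including the full index set.

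Since $K_\kappa$ is quadratic in $\kappa$, there is a generic ray on which the $K_n$ are distinct and those with $n\in S$ are the smallest. Let $I$ be the index set of the dominant term of $\tau_N$ on this ray. It is the greedy basis among the rows of $\mathcal D$, so $|I\cap S|=d_S(V)$. By (4.1) and Statement 1(d), along the ray
$$e^{-K_l}\Phi_l\to\bigl(1-c_l\mathbf 1_{x_1+2\kappa_lx_2>0}\bigr)\prod_{n\in I}(\kappa_l-\kappa_n).$$
For $l\notin I$ this limit is nonzero. These $\Phi_l$ thus have distinct exponential rates and are linearly independent. Hence $d_S(\widetilde V)\le|I\cap S|=d_S(V)$. ∎

Statements 2–4 prove part A.

## 5 Inverse problem

### 5.1 Formulation

From now on $K_\lambda=\lambda x_1+\lambda^2x_2-4\lambda^3t$. Let $r,c_n$ be any admissible data, and let $A$ be any real $\mathcal N\times M$ matrix of rank $M$. For given $(x,t)$, the Inverse problem asks for a locally bounded function $\Phi(\lambda)=\overline{\Phi(\bar\lambda)}$ that obeys (4.6) away from the $\kappa_n$ and satisfies
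$$\lim_{\lambda\to\infty}\lambda^{-M}e^{-K_\lambda}\Phi=1,\qquad\sum_n\Phi(\kappa_n+0)A_{nj}=0,\quad j=1,\dots,M.\tag{5.1}$$
The integral equations of [8, Sec. 5] are derived from this problem. The limits at $\kappa_n+0$ exist by Statement 5 below.

To prove necessity in part B we also need Miwa shifts. Fix real points $\lambda_1,\dots,\lambda_{\mathcal N}>\kappa_{\mathcal N}+1$ such that the matrix $[\log(\lambda_j-\kappa_n)]$ is nonsingular. For integers $k_j$ put
$$q=\prod_j(\lambda_j-\lambda)^{k_j},\qquad e^\vartheta=qe^{K_\lambda}.$$
The Inverse problem itself has $q=1$.

Let $E_d$ be the real vector space of functions $\Phi=e^\vartheta m$ such that $m$ is locally bounded, $m(\bar\lambda)=\overline{m(\lambda)}$, $m=O(|\lambda|^d)$ at infinity, and (4.6) holds away from the points $\kappa_n,\lambda_j$.

### 5.2 Removal of the singularities

Let $U$ be the union of disjoint discs of radius $\delta<1$ centred at the $\kappa_n$. In the $n$-th disc put $w=1-c_na_n\eta_\delta$. Here $0\le\eta_\delta\le1$ is a smooth radial cut-off, equal to 1 near $\kappa_n$ and supported in the disc. Outside $U$ put $w=1$. Since $c_n<1$,
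$$\mu=\frac{w^2-1}{w^2+1}\quad\text{satisfies}\quad|\mu|\le\mu_0<1,$$
with $\mu_0$ independent of $\delta$.

By admissibility, $r_0=r+\bar\partial\log w$ satisfies $|r_0|\le C_\delta\varrho$, where $\varrho=(1+|\omega|+|\omega\sigma|)^{-3}$. This weight obeys
$$\int|\omega|\varrho\,d^2\lambda<\infty,\qquad\lim_{R\to\infty}\sup_\lambda\int_{|\lambda'|>R}\frac{\varrho(\lambda')\,d^2\lambda'}{|\lambda-\lambda'|}=0.\tag{5.2}$$
The second relation follows from Hölder's inequality, since $\int\varrho\,d\omega=(1+|\sigma|)^{-1}$ is square integrable in $\sigma$.

Now set
$$F=w\operatorname{Re}\Phi+iw^{-1}\operatorname{Im}\Phi=e^\vartheta f.$$
A direct substitution turns (4.6) into $\bar\partial F=\mu\overline{\partial F}+r_0(\overline F-\mu F)$. With $\varepsilon=e^{\bar\vartheta-\vartheta}$, which has modulus 1, this reads
$$\bar\partial f-\varepsilon\mu\,\overline{\partial f}=\varepsilon(\mu\overline{\vartheta'}+r_0)\bar f-\mu r_0f.\tag{5.3}$$
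All coefficients of (5.3) are bounded.

Let $\mathcal C$ and $\mathcal B=\partial\mathcal C$ be the Cauchy and Beurling transforms. We use the following results from [16, Chs. 3–5].

- There is $p>2$ with $\mu_0\|\mathcal B\|_{L^p}<1$.
- If $|\nu|\le\mu_0\mathbf 1_U$, then $\bar\partial\zeta=\nu\partial\zeta$ has a unique homeomorphic solution $\zeta=\lambda+O(1/\lambda)$. These maps form a compact family of homeomorphisms.
- Every $W^{1,2}_{\rm loc}$ solution of that equation is an entire function of $\zeta$.

**Statement 5.** *Every nonzero $\Phi\in E_d$ has a factorization*
$$F=e^{\vartheta+\beta}Q(\zeta(\lambda)).\tag{5.4}$$
*Here $Q$ is a real polynomial of degree at most $d$, and $\zeta$ is a map of the above kind that commutes with conjugation. The function $\beta$ is continuous, real on the real axis and zero at infinity. It satisfies*
$$|\beta|\le C_\delta+C\delta^{2/p}\sup_U|\vartheta'|,\tag{5.5}$$
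*with constants independent of $x,t,q$, and with $C$ independent of $\delta$. Moreover, $\Phi(\kappa_n+0)=F(\kappa_n)$.*

*Proof.* Away from the $\kappa_n$, the function $\bar\partial m$ is locally bounded, so $f\in W^{1,2}_{\rm loc}$ there. Near $\kappa_n$, $f$ is bounded and $|\bar\partial f|\le\mu_0|\partial f|+\text{const}$. The Caccioppoli inequality with logarithmic cut-offs then gives $f\in W^{1,2}_{\rm loc}(\mathbb C)$.

Write (5.3) as $\bar\partial f=\nu\partial f+\alpha f$, with $|\nu|\le|\mu|$ and $|\alpha|\le2|r_0|+\mathbf 1_U|\vartheta'|$. Put
$$\beta=\mathcal C\bigl(\alpha+(1-\nu\mathcal B)^{-1}\nu\mathcal B\alpha\bigr),$$
where the inverse is taken in $L^p(U)$. Then $\bar\partial\beta=\nu\partial\beta+\alpha$ and
$$|\beta|\le\|\mathcal C\alpha\|_\infty+C\|\mathcal B\alpha\|_{L^p(U)}.$$
With (5.2), this gives (5.5), as well as continuity and decay.

The function $fe^{-\beta}$ solves the Beltrami equation with coefficient $\nu$. It is therefore an entire function of $\zeta$, and its growth makes it a polynomial. So far the symmetry of $f$ has not been used. It passes to $\nu$ and $\alpha$, and then by uniqueness to $\beta$, $\zeta$ and $Q$. Finally, $w=1$ on the real axis just to the right of $\kappa_n$. ∎

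**Statement 6.** *There is a unique $\phi\in E_0$ with $e^{-\vartheta}\phi\to1$ at infinity. It has the following properties.*

(a) *It is smooth in $x$ and continuous in $t$. The functions $\phi,\partial_{x_1}\phi,\dots,\partial_{x_1}^d\phi$ form a basis of $E_d$.*

(b) *It solves the heat equation with a real potential $u_0$ that is smooth in $x$.*

(c) *Put $\phi_n=\phi(\kappa_n+0)$. Every Wronskian $W_I=\operatorname{Wr}(\phi_n)_{n\in I}$, taken in $x_1$ with increasing indices, is positive. For every $\epsilon>0$,*
$$\Bigl|\log W_I-\sum_{n\in I}\vartheta(\kappa_n)\Bigr|\le C_\epsilon+\epsilon\Bigl(|x|+|t|+\sum_j|k_j|\Bigr).\tag{5.6}$$

(d) *If $r$ is replaced by $r\mathbf 1_{|\lambda|<R}$, the $\phi_n$ become smooth in $t$. As $R\to\infty$ they converge to the original ones, with all $x$-derivatives, locally uniformly in $(x,t)$.*

*Proof.* For $|\alpha|\le C\varrho$, let $\mathcal R\alpha=\mathcal C(\alpha+\alpha')$, where $\alpha'\in L^p(U)$ is the unique solution of $\alpha'=\varepsilon\mu\overline{\mathcal B(\alpha+\alpha')}$. This inverts the left side of (5.3). So (5.3), with $f\to1$, takes the form $f=1+\mathcal Tf$.

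By (5.2) and the Hölder continuity of Cauchy transforms, $\mathcal T$ is a compact real-linear operator on bounded continuous functions. Its values vanish at infinity. A solution of $f=\mathcal Tf$ decays, so it is zero by the factorization in the proof of Statement 5. Hence $1-\mathcal T$ is invertible. By uniqueness, the solution is symmetric.

For truncated $r$, the operator $\mathcal T$ is smooth in $(x,t)$. Each $x$-derivative of $\varepsilon$ produces a factor proportional to $\omega$ or $\omega\sigma$, which is absorbed by the decay of $r$. By (5.2), the truncated operators converge in norm with all $x$-derivatives, locally uniformly in $(x,t)$. This proves the regularity in (a), and also (d).

Equation (4.6) does not involve $x$, and the $x$-derivatives of $f$ vanish at $\lambda=\infty$. So $\partial_{x_1}^j\phi$ lies in $E_j$ and has leading coefficient 1. By (5.4), an element of $E_d$ with $m=o(|\lambda|^d)$ lies in $E_{d-1}$, where $E_{-1}=0$. This proves (a).

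Likewise $\phi_{x_2}-\phi_{x_1x_1}=e^\vartheta o(|\lambda|)$, so it equals $-u_0\phi$ for a real $u_0$. By (5.4), $\phi_1>0$, and evaluation at $\kappa_1+0$ shows that $u_0$ is smooth in $x$. This proves (b).

For (c), use induction on $|I|$, starting from $W_\emptyset=1$. Let $l=\max I$ and $J=I\setminus\{l\}$. The function $\operatorname{Wr}((\phi_n)_{n\in J},\phi)/W_J$ belongs to $E_{|J|}$, has leading coefficient 1, and vanishes at $\kappa_n+0$ for $n\in J$. By (5.4),
$$\frac{W_I}{W_J}=e^{\vartheta(\kappa_l)+\beta(\kappa_l)}\prod_{n\in J}\bigl(\zeta(\kappa_l)-\zeta(\kappa_n)\bigr).$$
The product is positive because $\zeta$ increases on the real axis. By compactness it is uniformly bounded above and below. Since the $\phi_n$ do not depend on $\delta$, we may take $\delta$ small in (5.5), which gives (5.6). ∎

### 5.3 The solvability criterion

Put $h_j=\sum_n\phi_nA_{nj}$. By the Binet–Cauchy formula,
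$$\tau=\operatorname{Wr}(h_1,\dots,h_M)=\sum_IA_IW_I.\tag{5.7}$$
Take $q=1$. By Statement 6(a), the conditions (5.1) are $M$ linear equations for the lower coefficients of $\Phi$ in the basis $\partial_{x_1}^j\phi$. Their determinant is $\tau$. So the Inverse problem is uniquely solvable at $(x,t)$ exactly when $\tau(x,t)\ne0$, and then
$$\Phi=\frac{\operatorname{Wr}(h_1,\dots,h_M,\phi)}\tau,\qquad u=u_0-2\partial_{x_1}^2\log|\tau|.\tag{5.8}$$

We use the Darboux–Crum identities [18], valid where $\tau\neq0$. For every solution $\phi$ of the heat equation with potential $u_0$, the first expression in (5.8) solves the heat equation with potential $u$. The function $\operatorname{Wr}(h_1,\dots,h_{M-1})/\tau$ solves the dual equation.

**Statement 7.** *For $q=1$, the function $\tau$ has no zeros in $\mathbb R^3$ if and only if $A$ is TNN. If the sums $\kappa_i+\kappa_j$, $i<j$, are distinct, then absence of zeros in one plane $t=\text{const}$ implies that $A$ is TNN.*

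*Proof.* Sufficiency follows from (5.7) and $W_I>0$. For necessity, we may assume that $\tau>0$.

*Step 1: leading minors.* Call $I$ *leading* for a direction $(x^0,t^0)$ if it maximizes $\sum_{n\in I}K_n(x^0,t^0)$ among the sets with $A_I\neq0$. By (5.6), if a direction has only one leading set, then $A_I>0$ for that set. Under the one-time hypothesis this is available for $t^0=0$. We claim that $A_I>0$ for every set that is leading for a direction $(x^0,0)$.

Ties among the $K_n(x^0,0)$ occur in pairs $\{i,j\}$ with $x_1^0+(\kappa_i+\kappa_j)x_2^0=0$. These pairs are disjoint and nested. Apply $\operatorname{diag}(e^{RK_n(x^0,0)})$ to the span of $A$ and let $R\to\infty$. The limit space has the minors $A_I$ for leading $I$, and its other minors vanish.

This space is invariant under the diagonal flow. It is therefore spanned by coordinate vectors and by vectors $e_i+se_j$, $s\ne0$, attached to some of the tied pairs. The leading sets arise by choosing one index from each of these pairs. Since the pairs are nested, replacing $i$ by $j$ multiplies $A_I$ by a factor that does not depend on the other choices.

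If the pairwise sums are distinct, there is at most one pair. Each choice is then the only leading set for some nearby direction with $t^0=0$, and the claim follows. In general, take a small $t^0\ne0$ and vary $x_1^0$ slightly. The planes $K_i=K_j$, namely
$$x_1+(\kappa_i+\kappa_j)x_2=4(\kappa_i^2+\kappa_i\kappa_j+\kappa_j^2)t,$$
are crossed one at a time. Each crossing changes one choice and joins two positive minors. So all the factors are positive, and the claim follows again.

Now fix $t$ and write $\phi^q,\tau^q$ to show the dependence on $q$. By the claim, (5.6) and compactness of the circle of directions, for each $q$,
$$\tau^q>0\quad\text{for all sufficiently large }|x|.\tag{5.9}$$

*Step 2: Miwa shifts.* Let $q'=(\lambda_j-\lambda)q$, and let $\varphi$ be the value of $\phi^q/q$ at $\lambda_j$. By (5.4) and Statement 6(b), it is a positive solution of the heat equation satisfied by $\phi^q$. We have
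$$\phi^{q'}=-\bigl(\partial_{x_1}-\varphi_{x_1}/\varphi\bigr)\phi^q.$$
Indeed, the right side divided by $qe^{K_\lambda}$ vanishes at $\lambda_j$. By (5.4) it remains bounded after division by $\lambda_j-\lambda$, since $\zeta$ is conformal near $\lambda_j$. It also has the required normalization. Consequently
$$\varphi\,\tau^{q'}=\operatorname{Wr}(h_1^q,\dots,h_M^q,\varphi).$$

If $\tau^q>0$ on the $x$-plane, then $\varphi\tau^{q'}/\tau^q$ solves a heat equation with a smooth potential. By (5.9) it is positive outside a compact set, so by the maximum principle it is positive everywhere.

Conversely, if $\tau^{q'}>0$ on the plane, then $\tau^q/(\varphi\tau^{q'})$ solves a dual heat equation with a smooth potential. It is positive for the same reason. Starting from $q=1$, we obtain $\tau^q>0$ on the plane for every $q$.

*Step 3: isolating a minor.* Let $A_I\ne0$. By the choice of the $\lambda_j$, there are integers $k_j$ for which $I$ is the only $M$-element set maximizing $\sum_{n\in I}\log q(\kappa_n)$. Replace $q$ by $q^R$ and let the integer $R$ tend to infinity, with $x=0$. By (5.6), the term $A_IW_I$ dominates (5.7). Hence $A_I>0$. ∎

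This proves part B.

## 6 Time evolution

In our normalization $r$, $c_n$ and $A$ do not depend on time. Multiplying $\Phi$ by $e^{4\lambda^3t}$ transfers the time dependence to the data, as $re^{4(\lambda^3-\bar\lambda^3)t}$ and $e^{-4\kappa_n^3t}A_{nj}$. This is the evolution found in [8].

**Statement 8.** *Let $q=1$ and let $A$ be TNN. Then the function $u$ in (5.8) solves (1.1) in the sense of distributions. It is bounded on $\mathbb R^3$ by a constant independent of $A$. For the scattering data of (1.3), $u(x,0)=u_N(x)+v(x)$.*

*Proof.* By Statement 6(d) and $\tau>0$, it suffices to prove the first two claims for truncated $r$, with a bound independent of the truncation. Then $u$ is smooth in $(x,t)$. At infinity,
$$e^{-K_\lambda}\Phi=\lambda^M(1+m_1/\lambda+\dots),$$
and $H\Phi=0$ gives $u=2\partial_{x_1}m_1$.

*The equation.* The function $\Phi_t+4\Phi_{x_1x_1x_1}-6u\Phi_{x_1}$ lies in $E_M$ and satisfies the linear relations in (5.1). By uniqueness it equals $b\Phi$ for some $b(x,t)$. Compatibility with $H\Phi=0$ gives
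$$b_{x_1}=3u_{x_1x_1}+3u_{x_2},\qquad u_t=b_{x_1x_1}-b_{x_2}-4u_{x_1x_1x_1}+6uu_{x_1}.$$
Eliminating $b$ gives (1.1).

*Location of zeros.* Suppose a nonzero element of $E_d$ satisfies the relations in (5.1). We show, by a sign variation argument of Gantmacher–Krein type [21], that its polynomial $Q$ has at least $M$ roots in $[\zeta(\kappa_1),\zeta(\kappa_{\mathcal N})]$.

Let $Q_1$ be the monic factor of $Q$ that contains exactly these roots. The remaining factor has one sign on the interval. So $\sum_nQ_1(\zeta(\kappa_n))\,y_nA_{nj}=0$ for some numbers $y_n>0$. By the Binet–Cauchy formula, the matrix
$$\Bigl[\sum_n\zeta(\kappa_n)^{i-1}y_nA_{nj}\Bigr]_{i,j=1}^M$$
has positive determinant. This excludes $\deg Q_1<M$.

Thus $\Phi$ has no zeros off $[\kappa_1,\kappa_{\mathcal N}]$. Put $Z=\Phi_{x_1}/\Phi$ and $R=1+2\max_n|\kappa_n|$, and let $\lambda_0$ be real with $|\lambda_0|\ge R$. The function
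$$\Phi^*=\Phi_{x_1}-Z(\lambda_0)\Phi\in E_{M+1}$$
also satisfies the relations in (5.1). So its only zero off the interval is a simple zero at $\lambda_0$.

*The bound.* Let $m$ be $e^{-K_\lambda}\Phi$ or $e^{-K_\lambda}\Phi^*$. Away from the $\kappa_n$ we have $\bar\partial m=\alpha m$ with $|\alpha|\le|r|$. By admissibility and (5.2), $\mathcal C\alpha$ vanishes at infinity and
$$|\mathcal C\alpha|\le C\Bigl(1+\sum_n\log^+\frac1{|\lambda-\kappa_n|}\Bigr).$$
From here on, constants are independent of $x,t,A,\lambda_0$ and the truncation.

Hence $me^{-\mathcal C\alpha}$ is a rational function with leading coefficient 1. Its poles lie at the $\kappa_n$ and have order at most $C$. The number of its zeros is therefore bounded, and we have located them above. For $|\lambda|\ge R$ it follows that $|e^{-K_\lambda}\Phi|\ge C^{-1}|\lambda|^M$ and $|e^{-K_\lambda}\Phi^*|\le C|\lambda|^M|\lambda-\lambda_0|$. Therefore
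$$|Z(\lambda)-Z(\lambda_0)|\le C|\lambda-\lambda_0|,\qquad|\lambda|\ge R.\tag{6.1}$$
Choosing the allowed $\lambda_0$ nearest to $\lambda$ gives $|\operatorname{Im}Z|\le C|\omega|$.

By (4.6), $\bar\partial Z=r(\overline\Phi/\Phi)(\overline Z-Z)$, so $|\bar\partial Z|\le C|\omega||r|$ for $|\lambda|\ge R$. At infinity $Z=\lambda+u/(2\lambda)+O(\lambda^{-2})$. Green's formula then gives
$$\pi i\,u=\oint_{|\lambda|=R}\bigl(Z-Z(R)\bigr)\,d\lambda+2i\int_{|\lambda|>R}\bar\partial Z\,d^2\lambda.$$
The first term is uniformly bounded by (6.1), and the second by (5.2).

*The initial value.* Let the columns of $A$ span $\widetilde V$. By Statements 3 and 4, $A$ is TNN and the Jost solution of (1.3) solves the Inverse problem at $t=0$. By uniqueness it coincides with (5.8). It therefore solves the heat equations with both potentials, $u(x,0)$ and $u_N+v$. Since it does not vanish at $\lambda=R$, the two potentials are equal. ∎

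This proves part C.

## 7 Conclusion

The scheme of [8] needs neither smallness of the perturbation nor strict positivity of the soliton data. Total nonnegativity of the discrete datum is the exact condition for global solvability of the Inverse problem, and every real Schwartz perturbation of a TNN soliton satisfies it.

Several questions are not answered here. We have not characterized which admissible data come from Schwartz perturbations. We have not described the spatial asymptotics of $u$ for $t\ne0$. The uniqueness we prove concerns the Direct and Inverse problems, not the Cauchy problem within a given class of solutions. Finally, our bound does not compare $u$ with $u_N$, as the small data estimate of [11] does.
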